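\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\vp}{\varphi}
\newcommand{\wh}{\widehat}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Br}{\operatorname{Br}}

\begin{document}

\title[Weighted estimates for curves and Fourier decay]{A weighted inequality for curves and its application to the average Fourier decay problem}
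\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove sharp weighted $L^2\to L^q$ extension estimates for every curve of finite type in $\R^d$, every $q\ge2$, and weights of every dimension $\al$. As an application, we determine the optimal decay rate of the $L^2$ averages, over such a curve, of the Fourier transform of a fractal measure. For nondegenerate curves this closes the gap left by Choi, Ham and Lee when $1<\al<d-1$. We also obtain the sharp range, apart from the endpoint, for the maximal extension operator of the moment curve when $d\ge3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge 2$ and let $\ga:[0,1]\to\R^d$ be a smooth curve of finite type. This means that at every $t$ the derivatives $\ga'(t),\ga''(t),\dots$ span $\R^d$. For $1\le k\le d$, let $a_k(t)$ be the least $n$ such that $\ga'(t),\dots,\ga^{(n)}(t)$ span a space of dimension $k$, and put $a_{d+1}(t)=\infty$. The curve is nondegenerate at $t$ if $a_k(t)=k$ for $1\le k\le d$. This fails at only finitely many points (see Lemma \ref{normal}). The moment curve $(t,t^2,\dots,t^d)$ is nondegenerate everywhere, and any real analytic curve not contained in a hyperplane has finite type.

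Suppose for the moment that $\ga$ is nondegenerate. Cut its $R^{-1}$-neighborhood $N_{R^{-1}}(\ga)$ into pieces $\theta$ of length $R^{-1/d}$, and let $F_\theta=(\Id_\theta\wh F)^\vee$. If $\wh F$ is supported in $N_{R^{-1}}(\ga)$, the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG} gives
\begin{equation}\label{dec}
\|F\|_{L^p(B_R)}^2\le C_\e R^\e\sum_\theta\|F_\theta\|_p^2,\qquad 2\le p\le d(d+1).
\end{equation}
For hypersurfaces, Gan and Wu \cite{GW} showed that a decoupling inequality below the critical exponent gains a power of $|Y|/R^d$ when $B_R$ is replaced by a small subset $Y$. Weighted forms of decoupling for the moment curve, aimed at Mizohata--Takeuchi estimates, appear in \cite{CLPY}.

In this paper we find the exact gain in \eqref{dec} at $p=2$ when $Y$ has dimension $\al$. It is convenient to work with the extension operator
\[
Ef(x)=\int_0^1e^{ix\cdot\ga(t)}f(t)\,dt .
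\]
For $0<\al\le d$, we call a Borel measure $w$ on $\R^d$ \emph{$\al$-dimensional} if $w(B(x,r))\le r^\al$ for all $x$ and all $r\ge1$. Throughout the paper we write
\begin{equation}\label{ms}
\al=d-m+s,\qquad m\in\{1,\dots,d\},\quad 0<s\le1,
\end{equation}
and we set
\[
V(\ell_1,\dots,\ell_d)=\ell_m^{\,s}\,\ell_{m+1}\cdots\ell_d .
\]
Covering by balls of radius $\ell_m$ shows that
\begin{equation}\label{box}
w(P)\lesssim V(\ell_1,\dots,\ell_d)\quad\text{for every box $P$ with sides }1\le\ell_1\le\dots\le\ell_d .
\end{equation}
Finally, define
\begin{equation}\label{kappa}
\ka(\al,q)=\max_{t\in[0,1]}\ \max_{u\ge0}\Big\{s\min\big(a_m(t)u,1\big)+\sum_{j=m+1}^d\min\big(a_j(t)u,1\big)-\frac{qu}2\Big\}.
\end{equation}

\begin{theorem}\label{main}
Let $\ga$ have finite type, $0<\al\le d$ and $2\le q<\infty$. For every $\al$-dimensional measure $w$, every $R\ge1$ and every $\e>0$,
\begin{equation}\label{main-est}
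\int_{B_R}|Ef|^q\,dw\le C_\e R^{\ka(\al,q)+\e}\,\|f\|_2^q .
\end{equation}
The exponent $\ka(\al,q)$ cannot be lowered.
\end{theorem}

Let $q=2$ and fix $t$. The expression in \eqref{kappa} is nondecreasing for $u\le1/a_{m+1}$, affine between $1/a_{m+1}$ and $1/a_m$, and decreasing afterwards. Hence $\ka(\al,2)=\al-\de(\al)$, where
\begin{equation}\label{delta}
\de(\al)=\min_{t\in[0,1]}\ \min\Big\{\frac1{a_m(t)},\ s+\frac{1-s\,a_m(t)}{a_{m+1}(t)}\Big\}.
\end{equation}
This gives the weighted form of \eqref{dec}.

\begin{corollary}\label{cor}
Let $\ga$ be nondegenerate, and let $Y\subset B_R$ satisfy $|Y\cap B(x,r)|\le r^\al$ for all $x$ and all $r\ge1$. If $\wh F$ is supported in $N_{R^{-1}}(\ga)$, then
\[
\|F\|_{L^2(Y)}^2\le C_\e R^\e\,R^{\al-d+1-\de(\al)}\sum_\theta\|F_\theta\|_2^2 .
\]
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor} assuming Theorem \ref{main}]
Let $h(\xi)$ be the measure of the set $\{t:|\xi-\ga(t)|\le2/R\}$, so that $h\gtrsim R^{-1}$ on the support of $\wh F$. Put $f_v(t)=(\wh F/h)(\ga(t)+v)$. By Fubini's theorem,
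\[
F(x)=(2\pi)^{-d}\int_{|v|\le2/R}e^{ix\cdot v}Ef_v(x)\,dv,\qquad
\int_{|v|\le 2/R}\|f_v\|_2^2\,dv=\int\frac{|\wh F|^2}{h}\lesssim R\|F\|_2^2 .
\]
Now use Cauchy--Schwarz in $v$, Theorem \ref{main} with $dw=\Id_Y\,dx$, and Plancherel's theorem.
\end{proof}

Here is the example of Knapp type that shows Theorem \ref{main} is sharp. Fix $t_0$ and write $a_j=a_j(t_0)$. The vectors $\be_j=\ga^{(a_j)}(t_0)/a_j!$ form a basis, and $\ga^{(n)}(t_0)$ lies in the span of those $\be_j$ with $a_j\le n$. Taylor's theorem therefore gives
\begin{equation}\label{taylor}
\ga(t)-\ga(t_0)=\sum_{j=1}^d(t-t_0)^{a_j}\psi_j(t)\,\be_j,\qquad \psi_j\in C^\infty,\quad\psi_j(t_0)=1 .
\end{equation}
Let $L=R^{-u}$ and $\ell_j=\min(L^{-a_j},R)$. For a small constant $c$, let $w$ have density $c\,\ell_m^{s-1}$ on
\begin{equation}\label{knapp}
P=\{x:\ |x\cdot\be_j|\le c\ \text{ for }j<m,\quad |x\cdot\be_j|\le c\,\ell_j\ \text{ for }j\ge m\}\subset B_R .
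\end{equation}
A ball of radius $r\ge1$ has measure at most $\min(\ell_m^{s-1}r^{d-m+1},\ell_m^sr^{d-m})\le r^\al$, and $\|w\|\sim V(\ell_1,\dots,\ell_d)$. Let $\tau\subset[0,1]$ be an interval of length $L/2$ with endpoint $t_0$. By \eqref{taylor},
\begin{equation}\label{flat}
|x\cdot(\ga(t)-\ga(t_0))|\le1/10\qquad(x\in P,\ t\in\tau).
\end{equation}
For $f=\Id_\tau$ we get $\int|Ef|^qdw\gtrsim L^{q/2}\|w\|\,\|f\|_2^q$. The best choice of $t_0$ and $u$ makes $L^{q/2}\|w\|\sim R^{\ka(\al,q)}$.

\bigskip

We now turn to the average decay problem. For $0<\al<d$, let
\[
I_\al(\mu)=\iint|x-y|^{-\al}\,d\mu(x)\,d\mu(y).
\]
The problem is to find the supremum of all $\de$ such that
\begin{equation}\label{decay}
\int_0^1|\wh\mu(R\ga(t))|^2\,dt\le C_\de R^{-\de}I_\al(\mu)
\end{equation}
for all $R\ge1$ and all positive measures $\mu$ supported in the unit ball.

For the circle the answer is due to Mattila \cite{Mattila} when $\al\le1$ and to Wolff \cite{Wolff} when $\al>1$. Erdo\u gan \cite{Erdogan} gave a bilinear proof of Wolff's theorem, and Erdo\u gan and Oberlin \cite{EO} treated degenerate plane curves. Nondegenerate curves in $\R^d$ were studied by Choi, Ham and Lee \cite{CHL}. For these curves the answer is known when $\al\le1$ and when $\al\ge d-1$. For $1<\al<d-1$, the estimates of \cite{CHL} give \eqref{decay} in the range
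\begin{equation}\label{old}
\de<\max\Big\{\frac sm,\ \frac{1+s}{m(1+s)+1}\Big\}.
\end{equation}
This matches the Knapp examples only when $\al$ is an integer. We know of no later improvement. The next theorem solves the problem for all $\al$ and all curves of finite type.

\begin{theorem}\label{decay-thm}
Let $\ga$ have finite type and let $0<\al<d$. Then \eqref{decay} holds for every $\de<\de(\al)$ and fails for every $\de>\de(\al)$, where $\de(\al)$ is given by \eqref{delta}. In particular, if $\ga$ is nondegenerate and $\al>1$, the optimal exponent is
\[
\de(\al)=\min\Big\{\frac1m,\ \frac{1+s}{m+1}\Big\}.
\]
\end{theorem}

This improves \eqref{old} for every noninteger $\al\in(1,d-1)$. For the twisted cubic in $\R^3$, the exponent is $\min(\al/3,1/2)$ on $[1,2]$. At $\al=3/2$ it equals $1/2$, while \eqref{old} gives $3/8$.

A variant of the argument handles $L^p$ data. Let $\ga$ be nondegenerate and put $b=sm+\sum_{j=m+1}^dj$. Thus $b=d\al$ for $\al\le1$, and $b=(d-1)\al+1$ for $1\le\al\le2$. Ham and Lee \cite{HL} extended Drury's theorem \cite{Drury} by proving that
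\begin{equation}\label{pq}
\|Ef\|_{L^q(w)}\lesssim\|f\|_p\qquad\text{for }\ q>b+1,\quad\frac bq+\frac1p<1,
\end{equation}
for all $\al$-dimensional $w$, under the further assumptions $q\ge2d$ and $d/q+1/p\le1$. These assumptions are redundant only when $\al\ge2$.

\begin{theorem}\label{pq-thm}
Let $\ga$ be nondegenerate. Suppose that $d\ge3$ and $3/d\le\al\le1$, or that $d\ge5$ and $1\le\al\le2$. Then \eqref{pq} holds with no further assumption. In particular, for every $d\ge3$,
\begin{equation}\label{maximal}
\Big\|\sup_{x_2,\dots,x_d\in\R}|Ef(x_1,x_2,\dots,x_d)|\Big\|_{L^q(\R,\,dx_1)}\lesssim\|f\|_q\qquad\text{for }q>d+1 .
\end{equation}
\end{theorem}

The range in \eqref{pq} is sharp up to its boundary, and so is the range in \eqref{maximal} for the moment curve. See Section \ref{sec-pq}.

\smallskip

Our proof of Theorem \ref{main} resembles the argument of \cite{GW} in two respects. There the gain arises in the broad case, from H\"older's inequality on $Y$ against an estimate at a larger exponent. It survives the narrow case because, after rescaling, only the largest portion of $Y$ in a single fat tube matters. Both mechanisms have analogues here. For curves, the estimate at the larger exponent is the multilinear inequality used in \cite{HL,CHL}, so refined decoupling is not needed.

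What a curve does not supply is the fat tubes. Wave packets confine the contribution of an arc to a slab that is thin in only one direction, and H\"older's inequality on such a slab is wasteful. The new ingredient is Step 2 below. Before each broad-narrow decomposition, a $TT^*$ argument reduces the problem to a box that is thin in $m$ directions. This is possible because rescaling flattens the weight in the last $d-m$ coordinates, and on such a flat region the kernel decays as it does for a curve in $\R^m$.

\begin{remark}
Theorems \ref{main} and \ref{decay-thm} cover all parameters, but Theorem \ref{pq-thm} does not. For $d\ge5$, for instance, it leaves out $1/d<\al<3/d$. It also says nothing about the plane. The planar version of \eqref{maximal} is the maximal extension problem studied by Wu \cite{Wu}, who reached $q>18/5$. See \cite{CGLW,ZZ} for later work on the underlying estimate.
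\end{remark}

\medskip

\noindent{\bf Notations:}
\begin{enumerate}
\item[$\bullet$] $B_R$ is the ball of radius $R$ centered at the origin, $\|w\|$ is the total mass of $w$, and $q'$ is the exponent dual to $q$. An empty product equals $1$.
\item[$\bullet$] $A\lesssim B$ means $A\le CB$. The constants $C,c$ may depend on $\ga,\al,p,q$. They never depend on $R$, $w$, $f$, the interval $\tau$ or the parameter $K$.
\item[$\bullet$] $A\lessapprox B$ means $A\le C_\e R^\e B$ for every $\e>0$.
\end{enumerate}

\section{Proof of Theorem \ref{main}}

We first put short arcs of $\ga$ in a normal form. Let $g_\circ(t)=(t,t^2/2!,\dots,t^d/d!)$. Let $\cG$ be the set of curves $g$ with $\|g-g_\circ\|_{C^{d+1}([0,1])}\le c_0$, where $c_0$ is a sufficiently small constant depending on $d$.

\begin{lemma}\label{normal}
Fix $t_0\in[0,1]$ and write $a_j=a_j(t_0)$. There is $c>0$ with the following property. Let $0<\eta,\si\le c$, and let $\tau\subset[0,1]$ be an interval of length $\eta\si$ contained in $\{\eta\le|t-t_0|\le2\eta\}$. Put $\la_j=\eta^{a_j}\si^j$. Then there are an affine bijection $\phi:[0,1]\to\tau$, a curve $g\in\cG$, and linear coordinates $y=y(x)$ with $|y|\sim|x|$, such that
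\begin{equation}\label{nf}
x\cdot\big(\ga(\phi(t))-\ga(\phi(0))\big)=\sum_{j=1}^d\la_j\,y_j\,g_j(t).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\tau$ lies to the right of $t_0$; the other case differs only by signs. For $1\le v\le2$ let $h_j(v)=v^{a_j}\psi_j(t_0+\eta v)$. By \eqref{taylor},
\[
x\cdot\big(\ga(t_0+\eta v)-\ga(t_0)\big)=\sum_j\eta^{a_j}(x\cdot\be_j)\,h_j(v).
\]
The Wronskian of $(v^{a_1})',\dots,(v^{a_k})'$ is a power of $v$ times $\prod_{j\le k}a_j\prod_{i<j\le k}(a_j-a_i)$. So, for small $\eta$, all leading principal minors of $(h_j^{(l)}(v))_{1\le j,l\le d}$ are $\sim1$.

Let $t_0+\eta v_0$ be the left endpoint of $\tau$. Gaussian elimination gives a triangular matrix $(c_{ji})$, bounded with bounded inverse, such that
\[
h_j-h_j(v_0)=\sum_{i\le j}c_{ji}H_i,\qquad H_i^{(l)}(v_0)=0\quad(0\le l<i),\qquad H_i^{(i)}(v_0)=1 .
\]
Define
\[
\phi(t)=t_0+\eta(v_0+\si t),\qquad g_i(t)=\si^{-i}H_i(v_0+\si t),\qquad y_i=\sum_{j\ge i}c_{ji}\,\eta^{a_j-a_i}\,(x\cdot\be_j).
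\]
Then \eqref{nf} holds, and $\|g-g_\circ\|_{C^{d+1}}\lesssim\si$. The matrix $(c_{ji}\eta^{a_j-a_i})$ is triangular, has bounded entries, and has diagonal entries of size $\sim1$. Hence $|y|\sim|x|$.
\end{proof}

In particular, $\ga$ is nondegenerate in a punctured neighborhood of every point. By compactness, finitely many of the neighborhoods $\{|t-t_0|<c\}$ cover $[0,1]$. We call an interval \emph{admissible} if it satisfies the hypothesis of Lemma \ref{normal} for one of these $t_0$. A subinterval of an admissible interval is admissible, with the same $t_0$ and $\eta$.

Fix $R\ge2$ and write $\ka=\ka(\al,q)$. For admissible $\tau$, define
\[
W(\tau)=V\big(\min(\la_1^{-1},R),\dots,\min(\la_d^{-1},R)\big),\qquad\cK(\tau)=|\tau|^{q/2}\,W(\tau).
\]

\begin{lemma}\label{vertices}
Every admissible $\tau$ satisfies $\cK(\tau)\le R^\ka$.
\end{lemma}

\begin{proof}
Write $\eta=R^{-u}$ and $\si=R^{-v}$. Then $\cK(\tau)=R^{G(u,v)}$, where
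\[
G(u,v)=s\min(a_mu+mv,1)+\sum_{j=m+1}^d\min(a_ju+jv,1)-\frac q2(u+v).
\]
Since $a_j$ increases with $j$, the lines $a_ju+jv=1$ do not meet one another in the quadrant $u,v\ge0$. They cut it into polygons whose vertices all lie on the axes. The function $G$ is affine on each polygon and tends to $-\infty$ at infinity, so its maximum is attained on an axis. On the axis $v=0$ it is the expression in \eqref{kappa} at the point $t_0$. On the axis $u=0$ it is the same expression at a nondegenerate point.
\end{proof}

We will use van der Corput's lemma in the following form \cite[Chapter VIII]{Stein}. Suppose that $1\le n\le d$, that $\|\vp\|_{C^{d+1}}\le C$, and that $\max_{1\le l\le n}|\vp^{(l)}(t)|\ge c$ at every point of an interval $J\subset[0,1]$. Then
\begin{equation}\label{vdc}
\Big|\int_Je^{ir\vp(t)}\,dt\Big|\le C'r^{-1/n}\qquad(r\ge1),
\end{equation}
where $C'$ depends only on $C$, $c$ and $d$. Indeed, $J$ splits into boundedly many intervals, on each of which a single derivative is at least $c/2$ in absolute value.

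\subsection{One step of the induction}

Fix an $\al$-dimensional measure $w$ supported in $B_R$. For an interval $\tau\subset[0,1]$, let $\bN(\tau)$ be the best constant in
\[
\int|Ef|^q\,dw\le\bN(\tau)\,\|f\|_2^q,\qquad\operatorname{supp}f\subset\tau .
\]

\begin{proposition}\label{step}
Let $K\ge2d$ be an integer, and divide an admissible interval $\tau$ into $K$ equal intervals $\tau'$. Then
\[
\bN(\tau)\le C\max_{\tau'}\bN(\tau')+CK^C(\log R)\,R^\ka .
\]
\end{proposition}

The proof takes five steps.

\medskip

\noindent{\bf Step 1. Rescaling}

Apply Lemma \ref{normal} to $\tau$, and put $z_j=\la_jy_j$. Let $\nu$ be the image of the measure $w/W(\tau)$ under $x\mapsto z$, and let
\[
E_gf(z)=\int_0^1e^{iz\cdot g(t)}f(t)\,dt .
\]
Divide $[0,1]$ into $K$ equal intervals $J$. Let $\bM$ be the best constant in
\begin{equation}\label{defM}
\int|E_gf|^q\,d\nu\le\bM\,\|f\|_2^q ,
\end{equation}
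and let $\bM_J$ be the best constant when $f$ is supported in $J$. For $f$ supported in $\tau$, we have $|Ef(x)|=|\tau|\,|E_g(f\circ\phi)(z)|$ and $\|f\circ\phi\|_2=|\tau|^{-1/2}\|f\|_2$. Therefore
\begin{equation}\label{NM}
\bN(\tau)=\cK(\tau)\,\bM,\qquad\bN(\phi(J))=\cK(\tau)\,\bM_J .
\end{equation}

Next we record what happens to the weight. Set
\[
A_j=\max(1,R\la_j),\qquad A_{d+1}=1,\qquad A=A_{m+1},\qquad\Pi=A_{m+1}\cdots A_d ,
\]
with $\Pi=1$ if $m=d$. Then $R\ge A_1\ge\dots\ge A_d\ge1$. For $r\ge1$,
\begin{equation}\label{identity}
\min(r\la_j^{-1},R)=\min(\la_j^{-1},R)\,\min(r,A_j),\qquad R=\min(\la_j^{-1},R)\,A_j .
\end{equation}
The measure $\nu$ has the following properties.
\begin{enumerate}
\item[(a)] It is supported in $\{z:|z_j|\le C_1A_j\text{ for all }j\}$.
\item[(b)] Every unit cube has measure $\lesssim1$.
\item[(c)] If $Q\subset\R^m$ is a cube of side $r\ge1$, then $\nu(Q\times\R^{d-m})\lesssim\min(r,A_m)^s\,\Pi$.
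\end{enumerate}
Property (a) holds because $|y|\lesssim R$ on the support of $w$. In the coordinates $y$, the part of this support that maps into a unit cube lies in a box with sides $\sim\min(\la_j^{-1},R)$, so (b) follows from \eqref{box}. For (c), the box has sides $\sim\min(r\la_j^{-1},R)$ for $j\le m$ and $\sim R$ for $j>m$, and we use \eqref{box} and \eqref{identity}.

For $0<\rho\le1$, define
\[
\cM(\rho)=\rho^{q/2}\,V\big(\min(\rho^{-1},A_1),\dots,\min(\rho^{-d},A_d)\big),\qquad\cM=\sup_{0<\rho\le1}\cM(\rho).
\]
Note that $\cM\ge\cM(1)=1$. By \eqref{identity}, $\cK(\tau)\cM(\rho)$ is the value of $\cK$ on a subinterval of $\tau$ of length $\rho|\tau|$. Lemma \ref{vertices} then gives $\cK(\tau)\cM\le R^\ka$. In view of \eqref{NM}, it remains to prove
\begin{equation}\label{goal}
\bM\lesssim\max_J\bM_J+K^C(\log R)\,\cM .
\end{equation}

\medskip

\noindent{\bf Step 2. Localization}

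Let $C_0$ be a large constant. Tile $\R^m$ by cubes $Q$ of side $C_0A$, and consider the sets $D=Q\times\R^{d-m}$. By (c),
\begin{equation}\label{massD}
\nu(D)\lesssim A^s\,\Pi .
\end{equation}
Let $\bM(D)$ be the best constant in \eqref{defM} when $\nu$ is restricted to $D$. We claim that
\begin{equation}\label{local}
\bM\lesssim\sup_D\bM(D)+(\log R)\,\cM .
\end{equation}

For $h\in L^{q'}(\nu)$, write $E_g^*h(t)=\int e^{-iz\cdot g(t)}h(z)\,d\nu(z)$ and $h_D=h\Id_D$. By duality, $\bM^{2/q}$ is the supremum, over $\|h\|_{L^{q'}(\nu)}=1$, of
\begin{equation}\label{TT}
\|E_g^*h\|_2^2=\sum_{D,D'}\langle E_g^*h_D,E_g^*h_{D'}\rangle .
\end{equation}
Since $q'\le2$, the pairs whose closures meet contribute at most
\[
3^m\sum_D\|E_g^*h_D\|_2^2\le3^m\sup_D\bM(D)^{2/q}\sum_D\|h_D\|_{L^{q'}(\nu)}^2\le3^m\sup_D\bM(D)^{2/q}.
\]

For the other pairs, put $r(z)=\max_{j\le m}|z_j|$ and $\mathsf K(z)=\int_0^1e^{iz\cdot g(t)}dt$. Their contribution is at most
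\begin{equation}\label{far}
\iint_{r(z-z')\ge C_0A}|\mathsf K(z-z')|\,|h(z)|\,|h(z')|\,d\nu(z)\,d\nu(z').
\end{equation}
Let $\zeta=z-z'$ be a difference that occurs here, and let $r=r(\zeta)$. By (a), $|\zeta_j|\le2C_1A\le2C_1r/C_0$ for $j>m$. So the function $r^{-1}\zeta\cdot g(t)$ is within $O(c_0+C_1/C_0)$, in $C^{d+1}$, of the polynomial $\sum_{j\le m}(\zeta_j/r)\,t^j/j!$. One of the numbers $\zeta_j/r$ is $\pm1$. Hence, at each point of $[0,1]$, one of the first $m$ derivatives of this polynomial is bounded below by a constant depending only on $d$. If $c_0$ is small and $C_0$ is large, \eqref{vdc} gives
\[
|\mathsf K(\zeta)|\lesssim r(\zeta)^{-1/m}.
\]
Together with (a) and (c), this shows that for every $z$ in the support of $\nu$,
\begin{equation}\label{schur}
\int_{r(z-z')\ge C_0A}|\mathsf K(z-z')|^{q/2}\,d\nu(z')\lesssim\sum_{\substack{A\le r\le CR\\ r\text{ dyadic}}}r^{-q/(2m)}\min(r,A_m)^s\,\Pi .
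\end{equation}
Take $\rho=r^{-1/m}$. For $j>m$ we have $\rho^{-j}\ge r\ge A\ge A_j$, so the summand in \eqref{schur} is exactly $\cM(\rho)$. The sum is therefore $\lesssim(\log R)\cM$.

Young's inequality says that a symmetric kernel whose rows have $L^{q/2}(\nu)$ norm at most $B$ maps $L^{q'}(\nu)$ to $L^q(\nu)$ with norm at most $B$. Thus \eqref{far} is $\lesssim((\log R)\cM)^{2/q}$, and \eqref{local} follows.

If $m=d$, then $A=\Pi=1$. Since $|E_gf|\le\|f\|_2$, \eqref{massD} gives $\bM(D)\lesssim1\le\cM$, and \eqref{goal} is proved. From now on we assume $m<d$.

\medskip

\noindent{\bf Step 3. Broad-narrow decomposition}

We use the decomposition of Bourgain and Guth \cite{BG}. Write $f_J=f\Id_J$. Call a tuple of the intervals $J$ \emph{separated} if no two of its entries are equal or adjacent, and define
\[
\Br f(z)=\max_{(J_1,\dots,J_d)\text{ separated}}\ \min_{1\le i\le d}|E_gf_{J_i}(z)|.
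\]
Any $2d$ of the intervals contain a separated $d$-tuple. So fewer than $2d$ of them satisfy $|E_gf_J(z)|>\Br f(z)$, and
\begin{equation}\label{bn}
|E_gf(z)|\le2d\max_J|E_gf_J(z)|+K\Br f(z).
\end{equation}

\medskip

\noindent{\bf Step 4. Narrow case}

Since $q\ge2$,
\begin{equation}\label{narrow}
\int\max_J|E_gf_J|^q\,d\nu\le\sum_J\bM_J\|f_J\|_2^q\le\max_J\bM_J\,\|f\|_2^q .
\end{equation}

\medskip

\noindent{\bf Step 5. Broad case}

By \eqref{local}, \eqref{bn} and \eqref{narrow}, the estimate \eqref{goal} will follow once we show that, for every $D$,
\begin{equation}\label{broad}
\int_D(\Br f)^q\,d\nu\lesssim K^C\cM\qquad\text{whenever }\|f\|_2=1 .
\end{equation}
The next lemma is a form of the multilinear estimate in \cite{HL,CHL}. We include the proof.

\begin{lemma}\label{multi}
For $1\le k\le d$ and $\|f\|_2=1$,
\[
\int(\Br f)^{2k}\,d\nu\lesssim K^C\prod_{j=k+1}^dA_j .
\]
\end{lemma}

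\begin{proof}
There are at most $K^k$ separated $k$-tuples. It therefore suffices to bound $\int|G|^2d\nu$ for $G=\prod_{i=1}^kE_gf_{J_i}$, where $J_1<\dots<J_k$ are separated.

The Fourier transform of $G$ is supported in a fixed ball. Hence $|G|^2\lesssim|G|^2*\Phi$ for a fixed rapidly decreasing even function $\Phi\ge0$. By (a) and (b),
\begin{equation}\label{lc}
\int|G|^2\,d\nu\lesssim\int|G|^2\,(\nu*\Phi)\,dz\lesssim\int|G(z)|^2\prod_{j>k}\Big(1+\frac{|z_j|}{A_j}\Big)^{-2}dz .
\end{equation}

Let $\bar g=(g_1,\dots,g_k)$, and let $\Psi(t_1,\dots,t_k)=\sum_i\bar g(t_i)$ on $J_1\times\dots\times J_k$. Its Jacobian is
\[
\det\big(g_j'(t_i)\big)_{i,j\le k}=\det\big(g_j'[t_1,\dots,t_i]\big)_{i,j\le k}\ \prod_{i<l}(t_l-t_i),
\]
where the square brackets denote divided differences. For $g=g_\circ$, the matrix of divided differences is triangular with diagonal entries $1/(i-1)!$. For $g\in\cG$ its entries change by $O(c_0)$. So the Jacobian is positive and $\gtrsim K^{-k^2}$.

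The map $\Psi$ is also injective. Indeed, $\Psi(t)-\Psi(t')=\sum_i(t_i-t_i')v_i$, where $v_i$ is the average of $\bar g'$ between $t_i'$ and $t_i$. The determinant of $v_1,\dots,v_k$ is an average of values of the Jacobian, so it is positive.

Now fix $z_{k+1},\dots,z_d$. The change of variables $\Psi$ and Plancherel's theorem give
\[
\int_{\R^k}|G(z)|^2\,dz_1\cdots dz_k\lesssim K^{k^2}\prod_{i=1}^k\|f_{J_i}\|_2^2\le K^{k^2}.
\]
Insert this in \eqref{lc} and integrate in the remaining variables.
\end{proof}

We prove \eqref{broad} in three ranges of $q$. The first contains the decay problem, and it is where the localization is used.

\smallskip

\emph{Case 1: $2\le q\le2(m+1)$.} Let $\vartheta=q/(2m+2)$, so that $1/(m+1)\le\vartheta\le1$. Apply H\"older's inequality on $D$, with \eqref{massD} and the case $k=m+1$ of Lemma \ref{multi}. We obtain
\[
\int_D(\Br f)^q\,d\nu\lesssim K^C\,(A^s\Pi)^{1-\vartheta}\,(\Pi/A)^{\vartheta}\le K^C\,A^{\frac{sm}{m+1}-\vartheta}\,\Pi .
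\]
Take $\rho=A^{-1/(m+1)}$. Then $\rho^{q/2}=A^{-\vartheta}$ and $\rho^{-m}\le A\le A_m$, while $\rho^{-j}\ge A\ge A_j$ for $j>m$. So the right-hand side equals $K^C\cM(\rho)$.

\smallskip

\emph{Case 2: $q=2(k+\vartheta)$, where $m+1\le k\le d-1$ and $0\le\vartheta\le1$.} Lemma \ref{multi} for $k$ and $k+1$, together with H\"older's inequality, gives
\[
\int(\Br f)^q\,d\nu\lesssim K^C\,A_{k+1}^{-\vartheta}\prod_{j>k}A_j .
\]
Take $\rho=A_{k+1}^{-1/(k+1)}$. Then $\rho^{-k}\le A_k$, and $\rho^{-j}\ge A_j$ for $j>k$. Keeping only the factors of $V$ with $j\ge k$, we find
\[
\cM(\rho)\ge\rho^{k+\vartheta}\rho^{-k}\prod_{j>k}A_j\ge A_{k+1}^{-\vartheta}\prod_{j>k}A_j .
\]

\smallskip

\emph{Case 3: $q\ge2d$.} Since $\Br f\le1$, Lemma \ref{multi} with $k=d$ bounds the integral by $CK^C\le CK^C\cM$.

\smallskip

This proves \eqref{broad}, and with it Proposition \ref{step}. \qed

\subsection{Iteration}

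Any interval $\tau$ of length at most $R^{-d}$ satisfies
\begin{equation}\label{trivial}
\bN(\tau)\le|\tau|^{q/2}\,w(B_R)\le1 .
\end{equation}
Given $\e>0$, take $K=2d\lceil R^\e\rceil$ and apply Proposition \ref{step} $n=\lceil d/\e\rceil$ times. The intervals that remain have length at most $R^{-d}$. Since $\ka\ge0$, every admissible $\tau$ satisfies
\[
\bN(\tau)\le C^n+nC^nK^C(\log R)\,R^\ka\le C_\e R^{\ka+C'\e},
\]
where $C'$ does not depend on $\e$.

Finally, decompose dyadically around each of the finitely many points $t_0$. This covers $[0,1]$ by $O(\log R)$ admissible intervals and $O(1)$ intervals of length at most $R^{-d}$. The triangle inequality and \eqref{trivial} give \eqref{main-est}. Sharpness was shown in the introduction. \qed

\section{Application}

We first deduce Theorem \ref{decay-thm} from Theorem \ref{main}. We then adapt the method to prove Theorem \ref{pq-thm}.

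\subsection{The decay estimate}

The passage from energy to a ball condition is due to Wolff \cite{Wolff}. Let $\mu\ne0$ be supported in the unit ball, let $R\ge2$, and define
\[
M(x)=\sup_{r\ge1/R}r^{-\al}\mu(B(x,r)).
\]
Then $M(x)\le\int|x-y|^{-\al}d\mu(y)$, and hence $\int M\,d\mu\le I_\al(\mu)$. On the support of $\mu$ we also have $\|\mu\|\lesssim M\le R^\al\|\mu\|$. So $\mu$ is the sum of $O(\log R)$ measures $\mu_\Lambda$, obtained by restricting it to the dyadic level sets $\{\Lambda\le M<2\Lambda\}$. These satisfy
\[
\mu_\Lambda(B(x,r))\lesssim\Lambda r^\al\quad(r\ge1/R),\qquad\Lambda\|\mu_\Lambda\|\le I_\al(\mu).
\]
For a small constant $c$, the image of $cR^\al\Lambda^{-1}\mu_\Lambda$ under $x\mapsto Rx$ is $\al$-dimensional. By duality, Cauchy--Schwarz and Theorem \ref{main},
\begin{align*}
\int_0^1|\wh{\mu_\Lambda}(R\ga(t))|^2dt&=\sup_{\|f\|_2=1}\Big|\int Ef(Rx)\,d\mu_\Lambda(x)\Big|^2\\
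&\le\|\mu_\Lambda\|\sup_{\|f\|_2=1}\int|Ef(Rx)|^2\,d\mu_\Lambda(x)\\
&\lessapprox\|\mu_\Lambda\|\,\Lambda\,R^{\ka(\al,2)-\al}\le R^{-\de(\al)}I_\al(\mu).
\end{align*}
Summing over $\Lambda$ proves \eqref{decay} for $\de<\de(\al)$.

\subsection{Sharpness of the decay rate}

Take the measure $w$ on the set \eqref{knapp}, with $t_0$ and $L$ chosen so that $L\|w\|\sim R^{\ka(\al,2)}$. It is $\al$-dimensional, it has bounded density, and $\al<d$. Hence $I_\al(w)\lesssim\|w\|\log R$.

Write $e^{-ix\cdot\ga(t_0)}w=\sum_{n=0}^3i^nw_n$ with $0\le w_n\le w$. By \eqref{flat},
\[
\Big|\int e^{ix\cdot(\ga(t)-\ga(t_0))}\,dw(x)\Big|\ge\|w\|/2\qquad(t\in\tau).
\]
So one of the four positive measures satisfies $\int_0^1|\wh{w_n}(\ga(t))|^2dt\gtrsim L\|w\|^2$. Let $\mu$ be its image under $x\mapsto x/R$. Then $\mu$ is supported in the unit ball, $I_\al(\mu)\lesssim R^\al\|w\|\log R$, and
\[
\int_0^1|\wh\mu(R\ga(t))|^2dt\gtrsim\frac{L\|w\|}{R^\al\log R}\,I_\al(\mu)\sim\frac{R^{-\de(\al)}}{\log R}\,I_\al(\mu).
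\]
This completes the proof of Theorem \ref{decay-thm}. \qed

\subsection{\texorpdfstring{$L^p$}{Lp} data and the maximal operator}\label{sec-pq}

To prove Theorem \ref{pq-thm}, we replace Lemma \ref{multi} by a $TT^*$ estimate for a product of two or three arcs. It rests on the fact that the phase cannot be highly degenerate on several arcs at once.

\begin{lemma}\label{product}
Let $g\in\cG$, let $(J_1,\dots,J_k)$ be separated, and put $\mathsf K_i(z)=\int_{J_i}e^{iz\cdot g(t)}dt$. Then
\[
\prod_{i=1}^k|\mathsf K_i(z)|\le C_K\,(1+|z|)^{-k^2/(d+k-1)}.
\]
\end{lemma}

\begin{proof}
Let $|z|\ge1$ and $\vp=z\cdot g/|z|$. For any $\xi_1,\dots,\xi_d\in[0,1]$, the matrix $(g_j^{(l)}(\xi_l))_{l,j}$ is within $O(c_0)$ of a bounded triangular matrix with ones on the diagonal. Therefore
\begin{equation}\label{cheb}
\max_{1\le l\le d}|\vp^{(l)}(\xi_l)|\gtrsim1 .
\end{equation}
Let $\e_0=cK^{-d}$. Let $n_i$ be the largest $n\in\{0,\dots,d\}$ for which some $t_i\in J_i$ satisfies $|\vp^{(l)}(t_i)|\le\e_0$ for all $1\le l\le n$.

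We claim that $\sum_in_i\le d-1$. If not, list $d$ nodes in which each $t_i$ occurs at most $n_i$ times. Distinct nodes are at least $K^{-1}$ apart. So for $1\le l\le d$, the divided difference of $\vp'$ at the first $l$ nodes is $O(\e_0K^d)$. It also equals $\vp^{(l)}(\xi_l)/(l-1)!$ for some $\xi_l$. This contradicts \eqref{cheb} if $c$ is small.

By the definition of $n_i$, we have $\max_{1\le l\le n_i+1}|\vp^{(l)}|>\e_0$ throughout $J_i$. Thus \eqref{vdc} gives $|\mathsf K_i(z)|\le C_K|z|^{-1/(n_i+1)}$. Finally, $\sum_i(n_i+1)^{-1}\ge k^2/(d+k-1)$ by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pq-thm}]
We may assume that $w$ has compact support and that $2\le p\le q<\infty$. The case $p>q$ follows from the case $p=q$ by H\"older's inequality. The case $p<2$ follows from the case $p=2$ by interpolation with the trivial $L^1\to L^\infty$ bound.

Take $k=2$ if $\al\le1$, and $k=3$ otherwise. We first check that
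\begin{equation}\label{range}
q\ge2k,\qquad q>\frac{2\al(d+k-1)}k .
\end{equation}
For $k=2$ we have $q>d\al+1\ge\max(4,\al(d+1))$. For $k=3$ we have $q>(d-1)\al+2\ge\max(6,\frac23\al(d+2))$, because $d\ge5$ and $1\le\al\le2$.

Let $\tau$ be an interval of length $L\le c$ with left endpoint $t_\tau$. Since $\ga$ is nondegenerate, Taylor's theorem gives \eqref{nf} with $\la_j=L^j$ and $y_j=x\cdot\ga^{(j)}(t_\tau)$. Let $\nu$ be the image of $L^bw$ under $z_j=L^jy_j$. By \eqref{box}, $\nu(B(z,r))\lesssim r^\al$ for all $r\ge1$.

For a separated $k$-tuple, consider the operator
\[
TF(z)=\int_{J_1\times\dots\times J_k}e^{iz\cdot(g(t_1)+\dots+g(t_k))}F(t)\,dt .
\]
The kernel of $TT^*$ is $\prod_i\mathsf K_i(z-z')$. By Lemma \ref{product} and \eqref{range}, its rows are bounded in $L^{q/(2k)}(\nu)$. By Young's inequality, $T$ maps $L^2$ to $L^{q/k}(\nu)$ with norm at most $C_K$. Applying this to $F=f_{J_1}\otimes\dots\otimes f_{J_k}$, we get
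\[
\int(\Br f)^q\,d\nu\le C_K\|f\|_2^q\le C_K\|f\|_p^q .
\]

Let $\bN_p(\tau)$ be the best constant in $\int|Ef|^qdw\le\bN_p(\tau)\|f\|_p^q$ for $f$ supported in $\tau$. We use \eqref{bn} and the inequality $\sum_J\|f_J\|_p^q\le\|f\|_p^q$, and then undo the rescaling. This yields
\[
\bN_p(\tau)\le C\max_{\tau'}\bN_p(\tau')+C_K\,L^{q/p'-b},
\]
where $\tau'$ runs over the $K$ equal parts of $\tau$. By assumption $q/p'>b$, so we can fix $K$ with $CK^{-(q/p'-b)}\le1/2$. After $n$ iterations the remainder is at most $C^nK^{-nq/p'}\|w\|$, which tends to $0$. The other terms form a convergent geometric series. Hence $\bN_p(\tau)\lesssim1$, and \eqref{pq} follows.

For \eqref{maximal}, let $x_1\mapsto(x_2(x_1),\dots,x_d(x_1))$ be any measurable map. The image of $\frac12dx_1$ on its graph is $1$-dimensional, and $b=d$ when $\al=1$. Apply \eqref{pq} with $p=q$ and take the supremum over such maps.
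\end{proof}

It remains to check that these ranges are sharp. The example \eqref{knapp} with $R=L^{-d}$ has $\|w\|\sim L^{-b}$, and so it forces $b/q+1/p\le1$.

Next, take $\sim L^{-1}$ disjoint intervals $\tau$ of length $L/2$. Translate their weights to points $x_\tau$ that are so far apart that the sum is $\al$-dimensional up to a constant. Let $f=\sum_\tau\pm e^{-ix_\tau\cdot\ga}\Id_\tau$. By Khintchine's inequality, some choice of signs gives $\int|Ef|^qdw\gtrsim L^{q-b-1}$. Since $\|f\|_\infty\le1$, this forces $q\ge b+1$.

Finally, for the moment curve let $f=\Id_{[1-L,1]}$. Consider the points $x$ for which $x\cdot\ga(t)=r(t-1)^d+\text{const}$, with $|r|\le cL^{-d}$. At these points $|Ef(x)|\gtrsim L$ and $|x_1|=d|r|$. So \eqref{maximal} requires $L^{q-d}\lesssim L$, that is, $q\ge d+1$.

\end{document}
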